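# Stochastic quantization from Hamiltonian dynamics beyond variance blowup: the Maxwell–Klein–Gordon equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Maxwell–Klein–Gordon equation on the two-dimensional torus, regularized on a lattice of mesh $2\pi/N$, with initial data drawn from its Gibbs measure. The variance of the current diverges logarithmically, so variance blowup occurs at the Gibbs measure itself. We prove that the divergence produces both noise and friction. Let $g$ be the charge. If $g^2\log N$ is of order one, the magnetic field converges in law to the solution of a stochastic wave equation whose noise and memory are given by the same Bessel kernel. If $g^2\log N\to\infty$, then on the time scale $g^2\log N$ it converges to a Markov process, the solution of a parabolic stochastic quantization equation driven by space-time white noise. The results hold at fixed mass if $g^2\log\log N\to0$. They hold at fixed charge if the mass grows faster than every power of $\log N$ and is at most $N^{1/2}$.

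## 1. Introduction

### 1.1. Overview

A solution theory for a dispersive equation with rough random data starts from a few polynomials in the random linear solution. Variance blowup is the failure of this first step: one of these polynomials has a divergent variance, and no subtraction repairs it [17, 18].

Hairer [11] showed for the KPZ equation that a limit survives if the noise is multiplied by a vanishing constant. Gerencsér and Toninelli [10] placed the constant on the nonlinearity. Li, Li, Oh, and Tzvetkov [14] carried this idea to the BBM equation, and Li, Li, Liu, Oh, and Tzvetkov [15] to the quadratic wave equation on $\mathbb T^2$. In [15], the random data turn into a Gaussian force with a Bessel covariance. In both dispersive results, the data are rougher than a Gibbs measure, the time interval is of order one, and the divergence produces only a force.

It is natural to ask what happens when variance blowup occurs at a Gibbs measure. A force cannot then appear alone, since it would destroy the equilibrium. Gauge theories pose exactly this question. Bringmann and Rodnianski [6] found that, in two dimensions and at the regularity of the free field, the Maxwell–Klein–Gordon current diverges already at the first Picard iterate. They identified this as a potential obstruction to probabilistic well-posedness.

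We show that this divergence turns the Hamiltonian dynamics into a Langevin dynamics. The high frequencies of the scalar field act as a heat bath for the magnetic field. In the limit, a deterministic and reversible flow becomes a stochastic quantization equation in the sense of Parisi and Wu [19].

### 1.2. Main results

Let $N$ be odd, $a=2\pi/N$, and $\Lambda=(a\mathbb Z/2\pi\mathbb Z)^2$. We write $\int$ for the average over $\Lambda$ or $\mathbb T^2$, and identify a function on $\Lambda$ with its trigonometric interpolant. Let $\tau_j$ be the shift by $a$ in direction $j$. Set $\partial_j=a^{-1}(\tau_j-1)$ and $\Delta=-\sum_j\partial_j^*\partial_j$.

The unknowns are complex fields $\phi,\psi$ and real vector fields $A,E$ with zero mean and zero divergence. Given a charge $g$ and a mass $m$, set
$$
D_j\phi=a^{-1}\big(e^{-igaA_j}\tau_j\phi-\phi\big),\qquad B=\operatorname{curl}A=\partial_1A_2-\partial_2A_1,
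$$
$$
\rho=\operatorname{Im}(\bar\phi\psi),\qquad \mathcal J_j=\operatorname{Im}(\bar\phi D_j\phi).
$$
The Maxwell–Klein–Gordon Hamiltonian in the Coulomb gauge is
$$
H=\frac12\int\Big(|E|^2+B^2+|\psi|^2+|D\phi|^2+m^2|\phi|^2\Big)+\frac{g^2}{2}\int\rho\,(-\Delta)^{-1}\rho, \tag{1.1}
$$
where $(-\Delta)^{-1}$ annihilates constants.

We also allow a self-interaction of the magnetic field, which makes the limits nonlinear. Let $\mathcal V:H^{-2}(\mathbb T^2)\to\mathbb R$ be of class $C^2$ and bounded together with its first two derivatives. Let $\mathcal V'$ be its gradient for the $L^2$ pairing. Examples are $\mathcal V=0$ and $\mathcal V(B)=\int\cos(f*B)$ with $f$ smooth. The Hamiltonian $H+\mathcal V(B)$ generates
$$
\begin{aligned}
&\partial_tA=E, &&\partial_tE=\Delta A+g\mathbf P\mathcal J-\operatorname{curl}^*\mathcal V'(B),\\
&(\partial_t-iA_0)\phi=\psi, &&(\partial_t-iA_0)\psi=-(D^*D+m^2)\phi .
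\end{aligned} \tag{1.2}
$$
Here $A_0=g^2(-\Delta)^{-1}\rho$, and $\mathbf P$ projects onto fields with zero mean and zero divergence. The flow is global and preserves the Gibbs measure $\mu^{\mathcal V}\propto e^{-H-\mathcal V}$. Let $B_N(t)$ be the magnetic field of the solution whose initial data have law $\mu^{\mathcal V}$.

We assume one of the following conditions on $g=g_N$ and $m=m_N$.

* **(A)** $m\ge1$ is fixed and $g^2\log\log N\to0$.
* **(B)** $g$ is bounded, $m\le N^{1/2}$, and $\log m/\log\log N\to\infty$.

The strength of the divergence is measured by
$$
\kappa_N^2=4\pi g^2\log(N/m). \tag{1.3}
$$

All limiting fields are real and have no zero mode. Let $\nu_0$ be the law of spatial white noise, and let $\nu\propto e^{-\mathcal V}\nu_0$. Convergence in law of processes means convergence in $L^2_{\rm loc}(\mathbb R_+;H^{-2})$ together with convergence of all finite-dimensional distributions.

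**Theorem 1.1.** *Assume (A) or (B), and suppose that $\kappa_N\to\infty$. Then $B_N(\kappa_N^2t)$ converges in law to the solution of*
$$
\partial_tB=-|\nabla|^3\big(B+\mathcal V'(B)\big)+\sqrt2\,|\nabla|^{3/2}\xi, \tag{1.4}
$$
*where $\xi$ is a space-time white noise and $B(0)$ is independent of $\xi$ with law $\nu$.*

Equation (1.4) is the stochastic quantization equation of $\nu$ with mobility $|\nabla|^3$. Under (B) the charge may be fixed. No vanishing constant is then put on the data or on the nonlinearity, and the divergence is absorbed by a change of time.

To describe the crossover from waves to diffusion, set
$$
\mathsf k(r)=\frac{J_1(r)}{r}=\frac1{2\pi}\int_0^{2\pi}\sin^2\theta\,\cos(r\cos\theta)\,d\theta,
$$
where $J_1$ is the Bessel function of order one. Let $\zeta$ be the centered Gaussian field with
$$
\mathbb E\big[\hat\zeta(t,n)\overline{\hat\zeta(t',n')}\big]=\mathbf 1_{n=n'}\,\mathsf k\big(|n|(t-t')\big).
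$$

**Theorem 1.2.** *Assume (A) or (B), and suppose that $\kappa_N\to\kappa\in[0,\infty)$. Then $B_N(t)$ converges in law to the solution of*
$$
\partial_t^2B-\Delta\big(B+\mathcal V'(B)\big)+\kappa^2\int_0^t\mathsf k\big((t-t')|\nabla|\big)\,\partial_{t'}B(t')\,dt'=\kappa|\nabla|\zeta, \tag{1.5}
$$
*where $B(0)$, $|\nabla|^{-1}\partial_tB(0)$, and $\zeta$ are independent, and the first two have laws $\nu$ and $\nu_0$.*

The nonlinearities in (1.4) and (1.5) are Lipschitz. Both equations therefore have unique global solutions with $B\in C(\mathbb R_+;H^{-2})$.

### 1.3. Earlier work

The closest mathematical results are [14, 15]. Theorem 1.2 corresponds to their weakly interacting limits, and its noise arises from an angular average, as in [15]. The memory term and Theorem 1.1 have no counterpart there.

The mechanism is known in physics as Landau damping by hard thermal loops. Bödeker, McLerran, and Smilga [3] and Arnold [1] described it for classical lattice gauge fields in three dimensions; see also [2]. The form of the effective equations and the relaxation rate $|n|^3/\kappa_N^2$ are thus physical predictions. To our knowledge, they had not been derived rigorously.

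Langevin equations have been obtained for particles coupled to harmonic reservoirs [9, 12], and fluctuating kinetic equations have been obtained for hard spheres at equilibrium [4]. Here the limit is a stochastic PDE, and the reservoir is the nonlinearly coupled ultraviolet part of the field. Parabolic dynamics for the Abelian Higgs model, with the noise given in advance, is studied in [5].

We borrow three ideas. The use of an invariant measure to control errors over long times appears in [4, 16]. The removal of non-conserved terms by time averaging is the Boltzmann–Gibbs principle of [7]. The correlation inequalities in Lemma 3.3 go back to Brydges, Fröhlich, and Seiler [8].

### 1.4. Remarks

**Remark 1.3.** The kernel $\mathsf k$ gives both the covariance of the noise and the friction in (1.5). This is the fluctuation–dissipation relation. Since $\int_0^\infty\mathsf k=1$, a slowly varying mode $n$ feels the friction $\kappa^2/|n|$. This explains the exponent $3$ in (1.4).

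**Remark 1.4.** We do not treat the case in which $g$ and $m$ are both fixed. Condition (A) misses it by a factor $\log\log N$. The obstacle is the current of the scalar modes below a threshold $K$ slightly larger than the powers of $\log N$. We can only bound its variance by $g^2\log K$.

**Remark 1.5.** The spatial zero modes of Maxwell's equations are omitted in (1.2). This amounts to a uniform neutralizing background charge and current.

## 2. Sketch of the proof

We never construct a continuum flow. Every error term is estimated at a single time, and invariance of the Gibbs measure gives the same estimate at all times.

Fix $n\ne0$, and let $\alpha$ be the $n$-th mode of $A$. Let $z_k^\pm$ be the normal modes of the free scalar field. For large $k$, the products $\overline{z_k^\sigma}z^\sigma_{k+n}$ play the role of a particle distribution. After subtracting a multiple of $\alpha$, they become variables $u_{k\sigma}$ that obey, up to small errors and when $\mathcal V=0$, the linearized Vlasov–Maxwell system
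$$
\partial_t^2\alpha+|n|^2\alpha=g\sum_{k,\sigma}c\,u,\qquad \partial_tu+i\Omega u=-g\bar c\,\partial_t\alpha-i\Omega\bar d\,b. \tag{2.1}
$$
Here $c,d,\Omega$ are explicit, and $b$ is the $n$-th mode of $A_0$. Eliminating $u$ gives a memory term and a force determined by $u(0)$. The contribution of $b$ disappears on averaging over the direction of $k$.

The proof has three ingredients.

1. **Comparison with the free field.** The norm of a polynomial under the Gibbs measure exceeds its Gaussian norm by at most a power of $\log N$. Any error that gains a power of the scalar frequency is therefore harmless.

2. **A normal form.** The cubic errors in the Vlasov equation gain nothing. They oscillate rapidly, except near collinear configurations, and a corrector removes them.

3. **A sharp bound on the current.** At low frequencies no logarithm may be lost. Integration by parts, a diamagnetic inequality, and the Ward identity show that the high frequencies account for the variance of the current up to $o(1)$.

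**Organization of the paper.** Section 3 contains the counting estimates and the estimates on the Gibbs measure. Section 4 derives the Vlasov equation. Section 5 treats the current and the initial data. Section 6 proves Theorems 1.1 and 1.2.

## 3. Preliminaries

### 3.1. Notations

Set $\ell=\log N$. Let $\mu\propto e^{-H}$, with expectation $\mathbb E$ and $L^2$ norm $\|\cdot\|$. Since $\mathcal V$ is bounded, the $L^p$ norms of $\mu$ and $\mu^{\mathcal V}$ are uniformly equivalent. Let $H_0$ and $\mu_0$ correspond to $g=0$, and write $\langle F,G\rangle_0=\mathbb E_0[F\bar G]$, with norm $\|\cdot\|_0$. Set
$$
\mathcal L=\{\cdot,H+\mathcal V\},\qquad \mathcal L_0=\{\cdot,H_0\}.
$$
Thus $\mathcal L$ generates a unitary group on $L^2(\mu^{\mathcal V})$.

We call $F$ *negligible*, and write $F\approx0$, if $\|F\|_{L^p(\mu)}=O(\ell^{-r})$ for all finite $p$ and $r$. We write $F\simeq F'$ if $F-F'\approx\mathcal LG$ for some negligible $G$. The symbol $o(1)$ refers to $L^2(\mu)$. Constants may depend on finitely many fixed modes $n$ and Laplace parameters $\lambda$.

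Under (B), set $K=m$. Under (A), choose $K\le N^{1/2}$ with $\log K/\log\ell\to\infty$ and $g^2\log K\to0$. In both cases,
$$
\ell^CK^{-c}\approx0\quad\text{for all }C,c>0,\qquad g^2\log(K/m)\to0. \tag{3.1}
$$

Frequencies belong to $\mathbb Z^2/N\mathbb Z^2$. Set
$$
\tilde k_j=\tfrac2a\sin\tfrac{ak_j}2,\quad \varpi_q=|\tilde q|,\quad \omega_k=(m^2+|\tilde k|^2)^{1/2},\quad \mathbf u_j(k)=\tfrac1a\sin(ak_j),\quad v_k=\frac{\mathbf u(k)}{\omega_k}.
$$
Sums involving $\varpi_q^{-1}$ omit $q=0$. With $\omega_*=\max(\omega_k,\omega_{k+q})$, we have $|\omega_k-\omega_{k+q}|\le\varpi_q\le2\omega_*$. Moreover,
$$
\sum_q(\varpi_q^{-2}+\omega_q^{-2})\lesssim\ell,\qquad \sum_q\varpi_q^{-2}\omega_{k+q}^{-2}\lesssim\ell\,\omega_k^{-2}. \tag{3.2}
$$
The second bound follows by splitting the sum at $\varpi_q=\omega_k/2$.

Let $X_q$ be the vector field with zero mean, zero divergence, and $\operatorname{curl}X_q=\varpi_qe^{iq\cdot x}$. These fields are orthonormal. Write $A=\sum\alpha_qX_q$ and $E=\sum\beta_qX_q$, so that $\hat B(q)=\varpi_q\alpha_q$. For $\sigma=\pm$, set
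$$
z_k^\sigma=\tfrac12\big(\omega_k\hat\phi(k)+i\sigma\hat\psi(k)\big),\qquad y_q^\sigma=\tfrac1{\sqrt2}(\varpi_q\alpha_q+i\sigma\beta_q).
$$
We call these scalar and photon variables. Under $\mu_0$ they are standard complex Gaussians, independent except for the relation $y^-_{-q}=\overline{y^+_q}$. Also $\mathcal L_0z_k^\sigma=-i\sigma\omega_kz_k^\sigma$ and $\mathcal L_0y_q^\sigma=-i\sigma\varpi_qy_q^\sigma$. The *kernel* of a Wick ordered homogeneous polynomial is its array of coefficients in these variables. The norm $\|\cdot\|_0$ is bounded by a constant times the square root of the sum of squares of any kernel, symmetric or not.

Let $\mathcal J^0$ be the current at $A=0$. Set $\mathsf J_q=\int\overline{X_q}\cdot\mathcal J^0$ and $\rho_q=\hat\rho(q)$. These are quadratic forms in the monomials $\overline{z_k^\sigma}z_{k+q}^{\sigma'}$, with respective kernels
$$
c_q(k)=\vartheta_q\frac{\epsilon_q\cdot\mathbf u(k+q/2)}{\omega_k\omega_{k+q}},\qquad d_q^{\sigma\sigma'}(k)=-\frac12\Big(\frac{\sigma'}{\omega_k}+\frac{\sigma}{\omega_{k+q}}\Big). \tag{3.3}
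$$
Here $|\vartheta_q|=1$ and $\epsilon_q=\tilde q^\perp/|\tilde q|$. Since $\epsilon_q\cdot\mathbf u(\pm q/2)=0$, the numerator of $c_q(k)$ is $O(\min(\omega_k,\omega_{k+q}))$. Hence
$$
|c_q(k)|\lesssim\omega_*^{-1},\qquad \|\mathsf J_q\|_0^2+\|\rho_q\|_0^2\lesssim\ell. \tag{3.4}
$$

Expanding the exponential in $D_j$ gives $H=H_0+H_3+H_C+H_4+H_R$, where
$$
H_3=-g\sum_q\alpha_q\overline{\mathsf J_q},\qquad H_C=\frac{g^2}2\sum_q\varpi_q^{-2}|\rho_q|^2,\qquad H_4=\frac{g^2}2\sum_j\int A_j^2\operatorname{Re}(\bar\phi\,\tau_j\phi).
$$
The remainder $H_R$ depends only on $(A,\phi)$. Before projection by $\mathbf P$, its $L^2$ gradient is bounded at each site by $N^{-1}$ times a fixed polynomial in the neighboring values of $|A|$ and $|\phi|$.

Charge conjugation is the map $(A,E,\phi,\psi)\mapsto(-A,-E,\bar\phi,\bar\psi)$. It preserves the Poisson bracket, $\mu_0$, $H_0$, and $H_3$. It sends $z_k^\sigma$ to $\overline{z^{-\sigma}_{-k}}$ and $\rho$ to $-\rho$. The words *even* and *odd* refer to this map.

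From now on, fix $n\in\mathbb Z^2\setminus\{0\}$ and write
$$
\alpha=\alpha_n,\qquad\beta=\beta_n,\qquad b=g^2\varpi_n^{-2}\rho_n.
$$
A *symbol* is a function $h(k,\sigma)$, and $(h,h')=\sum_{k,\sigma}h\overline{h'}$. We use the symbols
$$
c=c_n(k),\qquad d=d_n^{\sigma\sigma}(k),\qquad \Omega=\sigma(\omega_{k+n}-\omega_k),\qquad \chi=\chi_0\Big(\frac{\omega_k+\omega_{k+n}}K\Big).
$$
Here $\chi_0:\mathbb R_+\to[0,1]$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. Under (B) we have $\chi\equiv1$. Summing over $\sigma$ shows that $(\chi c,d)=0$. Define
$$
W(h)=\sum_{k,\sigma}h\,\overline{z_k^\sigma}z^\sigma_{k+n},\qquad U(h)=W(h)-g\,(h,c)\,\alpha. \tag{3.5}
$$

Let $T=\kappa_N^2$ in the setting of Theorem 1.1, and $T=1$ in that of Theorem 1.2. For $\lambda>0$, set
$$
s=\lambda/T,\qquad h_\lambda=\frac{\chi c}{s+i\Omega}.
$$
Note that $\ell^{-1}\lesssim s\lesssim1$.

A symbol $h$ is *admissible* if it is supported in $\omega_k\gtrsim K$, if $|h|\le\ell^C\omega_k^{-1}$, and if its first differences in $k$ are bounded by $\ell^C\omega_k^{-2}$. The symbol $h_\lambda$ is admissible. Moreover, $W(h_\lambda)$ is odd, because $(k,\sigma)\mapsto(-k-n,-\sigma)$ preserves $\chi$ and $\Omega$ and changes the sign of $c$.

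### 3.2. Counting estimates and angular averaging

**Lemma 3.1.** *Let $1\le M\lesssim N$.*

(i) *There are $O(M^{4-1/16})$ pairs $(k,q)$ with $\omega_*\sim M$ and $|\omega_k\pm\omega_{k+q}\pm\varpi_q|\lesssim M^{1/2}$ for some choice of signs.*

(ii) *For $\eta>0$, there are $O(\eta^{1/2}M^2+M)$ frequencies $k$ with $\omega_k\sim M$ and $|n\cdot v_k|\le\eta$.*

*Proof.* The sine has nondegenerate critical points. Hence, among the integers $|x|\lesssim M$, at most $O(\eta^{1/2}M+1)$ place $a^{-1}\sin(ax)$ in a given interval of length $\eta M$. The same holds for $|\frac2a\sin\frac{ax}2|$. If $n_1\neq0$, say, fixing $k_2$ gives (ii).

For (i), multiply the four expressions $\omega_k\pm\omega_{k+q}\pm\varpi_q$. This gives
$$
\big|4\omega_k^2\varpi_q^2-(\omega_{k+q}^2-\omega_k^2-\varpi_q^2)^2\big|\lesssim M^{7/2}.
$$
The identity $\sin^2(x+y)-\sin^2x-\sin^2y=2\sin x\sin y\cos(x+y)$ shows that
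$$
|\omega_{k+q}^2-\omega_k^2-\varpi_q^2|\le2\sum_j|\tilde k_j\tilde q_j|.
$$
Since $\omega_k\ge|\tilde k|$, Lagrange's identity yields
$$
\big||\tilde k_1||\tilde q_2|-|\tilde k_2||\tilde q_1|\big|\lesssim M^{7/4}.
$$
Either $|\tilde k_1|\le M^{7/8}$, or the other variables confine $|\tilde q_2|$ to an interval of length $O(M^{7/8})$. In both cases we apply the first observation with $\eta\sim M^{-1/8}$. ∎

In the settings of Theorems 1.1 and 1.2, respectively, set
$$
\gamma(\lambda)=\frac1{|n|},\qquad\qquad \gamma(\lambda)=\kappa^2\,\frac{\sqrt{\lambda^2+|n|^2}-\lambda}{|n|^2}. \tag{3.6}
$$
The second function is the Laplace transform of $\kappa^2\mathsf k(|n|t)$.

**Lemma 3.2 (angular averaging).** *Let $\lambda,\lambda'>0$ and $s'=\lambda'/T$. As $N\to\infty$,*
$$
g^2s\,(h_\lambda,c)\to\lambda\gamma(\lambda),\qquad g^2s\,(h_\lambda,d)\to0,
$$
$$
g^2ss'\,(h_\lambda,h_{\lambda'})\to\frac{\lambda\lambda'}{\lambda+\lambda'}\big(\gamma(\lambda)+\gamma(\lambda')\big).
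$$

*Proof.* With $\epsilon=n^\perp/|n|$, we have
$$
\Omega=\sigma n\cdot v_k+O(\omega_k^{-1}),\quad c=\vartheta_n\frac{\epsilon\cdot v_k}{\omega_k}+O(\omega_k^{-2}),\quad d=-\frac{\sigma}{\omega_k}+O(\omega_k^{-2}).
$$
By (3.1), the remainders contribute negligibly. After summing over $\sigma$, the first two expressions become $2g^2\sum_k\chi\,\omega_k^{-2}\Phi(v_k)$, up to a unimodular factor in the second. The functions $\Phi$ are
$$
\Phi_1(v)=\frac{s^2(\epsilon\cdot v)^2}{s^2+(n\cdot v)^2},\qquad \Phi_2(v)=\frac{s\,(\epsilon\cdot v)(n\cdot v)}{s^2+(n\cdot v)^2}.
$$
For $|v|\le1$, both satisfy $|\Phi|\lesssim s/(s+|n\cdot v|)$ and $|\nabla\Phi|\lesssim s^{-1}$. By Lemma 3.1(ii), each dyadic shell $\omega_k\sim M\gtrsim K$ contributes $O(s^{1/2})$ to the sum. The average $\langle\Phi\rangle$ over the unit circle is also $O(s^{1/2})$.

On the shell $M\le|k|<2M$ with $K\le M\le N/4$, we have
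$$
\big|v_k-k/|k|\big|+\big||k|^2\omega_k^{-2}-1\big|\lesssim m^2M^{-2}+M^2N^{-2}.
$$
By comparison with an integral, this shell contributes $2\pi\log2\,\langle\Phi\rangle$ with an error
$$
O\Big(\min\big\{s^{1/2},\ s^{-1}(m^2M^{-2}+M^2N^{-2}+M^{-1})\big\}\Big).
$$
Only $O(1)$ shells near $K$ and $N$ need separate treatment, and each contributes $O(s^{1/2})$. Summing over the shells and using (3.1), we obtain
$$
2g^2\sum_k\chi\,\omega_k^{-2}\Phi(v_k)=\kappa_N^2\langle\Phi\rangle+O\big(g^2s^{1/2}\log(2+s^{-1})\big)+o(1).
$$
The error tends to zero, since $s\to0$ in Theorem 1.1 and $g\to0$ in Theorem 1.2. Finally,
$$
\langle\Phi_1\rangle=\frac{s\,(\sqrt{s^2+|n|^2}-s)}{|n|^2},\qquad\langle\Phi_2\rangle=0.
$$

The same argument applies with $\chi^2$ in place of $\chi$. The third limit therefore follows from the identity
$$
\frac{s+s'}{(s+i\Omega)(s'-i\Omega)}=\frac1{s+i\Omega}+\frac1{s'-i\Omega}.\qquad∎
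$$

### 3.3. Estimates on the Gibbs measure

**Lemma 3.3.**

(i) *For every real linear form $f$, we have $\mathbb Ee^{f(A)}\le\mathbb E_0e^{f(A)}$. In particular, $\|\hat B(q)\|\le1$.*

(ii) *We have*
$$
\big|\mathbb E[\bar\phi\,e^{-igaA_j}\tau_j\phi]\big|\le\Sigma:=2\sum_k\cos(ak_1)\,\omega_k^{-2},
$$
*and all moments of $\phi(x)$ are bounded by those under $\mu_0$.*

(iii) *We have $\|b\|\lesssim|g|$.*

*Proof.* Let $\eta$ be a real Gaussian field with covariance $(-\Delta)^{-1}$, so that $e^{-H_C}=\mathbb E_\eta e^{ig\int\eta\rho}$. After integrating over $\psi$, the law of $(A,\phi)$ is a marginal of the density proportional to
$$
\exp\Big(-\frac12\int\big(B^2+|\partial\eta|^2+|D\phi|^2+(m^2+g^2\eta^2)|\phi|^2\big)\Big).
$$
Given $(A,\eta)$, the field $\phi$ is a centered Gaussian with covariance $2(D^*D+m^2+g^2\eta^2)^{-1}$. Expand this inverse as a Neumann series in its off-diagonal part. Its entries are then bounded in modulus by those of $2(-\Delta+m^2)^{-1}$. This proves (ii).

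Let $w(A)$ be the density of $A$ relative to its law under $\mu_0$. Expand the exponentials of the terms $\operatorname{Re}(\bar\phi e^{-igaA_j}\tau_j\phi)$ in power series, and integrate over the phases of $\phi$. This gives $w(A)=\sum_pw_pe^{ip(A)}$, with real linear forms $p$ and summable coefficients $w_p\ge0$. Since $\mathbb E_0e^{ip(A)}>0$, we have $\mathbb E_0w(A+A')\le\mathbb E_0w(A)=1$ for every deterministic $A'$. The Cameron–Martin formula now gives (i).

Given $(A,\phi)$, the field $\psi$ is a centered Gaussian. Its precision form dominates $\int|\psi|^2+g^2\varpi_n^{-2}|\rho_n|^2$. Hence $g^2\varpi_n^{-2}\|\rho_n\|^2\lesssim1$, which proves (iii). ∎

**Lemma 3.4.** *For every polynomial $F$ of degree at most $r$ on phase space and every finite $p$,*
$$
\|F\|_{L^p(\mu)}\le C_{p,r}\,\ell^{5r}\|F\|_0 .
$$

*Proof.* Normalize $\|F\|_0=1$. Let $\mathcal G=\{\|A\|_\infty\le\ell^2\}$. Lemma 3.3(i) gives $\mu(\mathcal G^c)\le e^{-c\ell^3}$.

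Every moment of a single variable $y$ or $z$ under $\mu$ is bounded by a power of $N$. For $A$ and $\phi$ this follows from Lemma 3.3. The fields $E$ and $\psi$ are conditionally Gaussian with covariance at most that under $\mu_0$. Expanding $F$ in Hermite polynomials gives $\|F\|_{L^{2p}(\mu)}\le N^C$. Thus $\mathcal G^c$ contributes $o(1)$.

Write $d\mu/d\mu_0=\mathcal Z^{-1}e^{-(H-H_0)}$. By (3.2) and (3.4), we have $\mathbb E_0(H-H_0)\lesssim\ell^2$. Jensen's inequality gives $\mathcal Z\ge e^{-C\ell^2}$.

Let $\delta=\ell^{-6}$. Dropping $H_C\ge0$ and integrating over $\phi$, we obtain
$$
\mathbb E_0\big[e^{-(1+\delta)(H-H_0)}\mid A\big]\le\frac{\det(-\Delta+m^2)}{\det\mathcal M},\qquad \mathcal M=(1+\delta)D^*D+\delta\Delta+m^2,
$$
provided that $\mathcal M>0$. The diagonal entries of $\mathcal M$ equal $4a^{-2}+m^2$. On $\mathcal G$, its nonzero off-diagonal entries have modulus
$$
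a^{-2}\big|(1+\delta)e^{-igaA_j}-\delta\big|\le a^{-2}+\delta g^2\ell^4\le a^{-2}+\ell^{-1}.
$$
Hence $\mathcal M>0$. Expand $\log\det\mathcal M$ in powers of the off-diagonal part and take absolute values. This gives $\det\mathcal M\ge\det(-\Delta+m^2-4\ell^{-1})$. By (3.2), the ratio of determinants is bounded.

It follows that $\mathbb E_0[\mathbf 1_{\mathcal G}(d\mu/d\mu_0)^{1+\delta}]\le e^{C\ell^2}$. Hölder's inequality then gives
$$
\mu(\mathcal E\cap\mathcal G)\le e^{C\ell^2}\mu_0(\mathcal E)^{\delta/2}
$$
for every event $\mathcal E$. Gaussian polynomials satisfy $\mu_0(|F|>t)\le Ce^{-ct^{2/r}}$; see [13, Theorem 6.7]. Integrating the resulting tail bound over $t\ge\ell^{5r}$ proves the lemma. ∎

In particular, a polynomial of bounded degree with Gaussian norm $O(\ell^CK^{-c})$ is negligible. We use this without further comment.

## 4. The linearized Vlasov equation

### 4.1. Derivatives of the Hamiltonian along linear fields

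Consider a complex vector field of the form
$$
Y=\sum_{k,\sigma,\sigma'}\Big(f_1\,\overline{z_k^\sigma}\,\frac{\partial}{\partial\overline{z_{k+n}^{\sigma'}}}+f_2\,z_{k+n}^{\sigma'}\frac{\partial}{\partial z_k^\sigma}\Big), \tag{4.1}
$$
where $f_1,f_2$ depend on $(k,\sigma,\sigma')$ and are supported in $\omega_k\gtrsim K$. It has zero divergence, because $n\ne0$. The quadratic form $S=YH_0$ has kernel $f_1+f_2$ in the monomials $\overline{z_k^\sigma}z_{k+n}^{\sigma'}$.

If $F$ is a quadratic form in these monomials with kernel $f$, then $Y=\{F,\cdot\}$ has the form (4.1), with
$$
f_1=-i\sigma'\omega_{k+n}f,\qquad f_2=i\sigma\omega_kf. \tag{4.2}
$$
In this case $S=\mathcal L_0F$ and $YH=\mathcal LF$.

For a Wick ordered polynomial $P$, Wick's rule gives
$$
YP={:}YP{:}+\mathcal C_SP,\qquad \mathcal C_S=\sum(f_1+f_2)\frac{\partial^2}{\partial z_k^\sigma\,\partial\overline{z_{k+n}^{\sigma'}}}. \tag{4.3}
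$$
The first term replaces one variable of $P$ by another. The second contracts two variables, and it depends on $Y$ only through $S$. Set
$$
\mathcal D(S)=S-g\langle S,\mathsf J_n\rangle_0\,\alpha+\langle S,\rho_n\rangle_0\,b.
$$
In particular, $\mathcal D(W(h))=U(h)+(h,d)\,b$.

**Lemma 4.1.**

(i) *If $|f_1|+|f_2|\le\ell^C\omega_k^{-1}$, then $YH\approx\mathcal D(S)$.*

(ii) *If $Y=\{W(h),\cdot\}$ with $h$ admissible, then $YH\approx\mathcal D(S)+Q$, where $Q={:}YH_3{:}$.*

*In case (ii), $Q$ is a combination of monomials $y^\pm_{-q}\overline{z_k^\sigma}z^{\sigma'}_{k+q+n}$. Its kernel is supported in $\omega_*\gtrsim K$ and satisfies*
$$
|Q|\le\frac{\ell^C}{\varpi_q\,\omega_*},\qquad\qquad |Q|\le\frac{\ell^C}{\omega_*^2}\quad\text{if }\sigma=\sigma'. \tag{4.4}
$$

*Proof.* In both cases $|f_1|+|f_2|\le\ell^C$, and the kernel of $S$ is bounded by $\ell^C\omega_k^{-1}$. We decompose $H$ into Wiener chaoses and apply (4.3).

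*The remainder.* By Cauchy–Schwarz, $|YH_R|$ is bounded by the $L^2_x$ norms of $Y\phi$ and $Y\bar\phi$ times that of the gradient of $H_R$. The former have moments $O(\ell^C)$, and the latter has moments $O(\ell^C/N)$. Hence $YH_R\approx0$.

*The second chaos components of $H_4$ and $H_C$.* The photon part is annihilated by $Y$. The scalar part is diagonal in $k$, with kernel $O(\ell\omega_k^{-2})$ by (3.2). Applying $Y$ gives no constant term, since $n\neq0$. The result has norm $O(\ell^C/K)$.

*The fourth chaos component of $H_4$.* The kernel of ${:}YH_4{:}$ is bounded by $\ell^C$ times the product of the four inverse frequencies. One of the frequencies is $\gtrsim K$, and its momentum is determined by the other three. By (3.2), the norm is $O(\ell^C/K)$.

The contraction has the factor $\sum_{\omega_k\gtrsim K}\ell^C\omega_k^{-3}\lesssim\ell^C/K$. This multiplies a quadratic form in $A$ of norm $O(1)$. Both terms are negligible.

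*The contractions of $H_3$ and $H_C$.* We have $\mathcal C_SH_3=-g\langle S,\mathsf J_n\rangle_0\alpha$. In $\mathcal C_S({:}H_C{:})$, the terms with both derivatives on the same factor $\rho_{\pm q}$ sum to $\langle S,\rho_n\rangle_0b$. The other terms give a quadratic form with kernel bounded by
$$
\frac{\ell^C}K\sum_q\varpi_q^{-2}(\omega_k^{-2}+\omega_{k+q}^{-2})\lesssim\frac{\ell^C}{K\omega_k^2}.
$$
This form is negligible.

*The remaining terms in case (i).* Here $|f_1|+|f_2|\le\ell^C/K$. By (3.4), the term ${:}YH_3{:}$ is negligible, and $\|{:}Y\rho_q{:}\|_0\le\ell^C/K$.

*The remaining terms in case (ii).* Suppose that $P$ has kernel $p(k)$ in the monomials $\overline{z_k^\sigma}z_{k+q}^{\sigma'}$. By (4.2), the coefficient of $\overline{z_k^\sigma}z_{k+q+n}^{\sigma'}$ in ${:}YP{:}$ is
$$
i\sigma'\omega_{k+q}\,h(k+q,\sigma')\,p(k)-i\sigma\,\omega_{k+n}\,h(k,\sigma)\,p(k+n). \tag{4.5}
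$$
It is supported in $\omega_*\gtrsim K$. If $\sigma=\sigma'$ and $\varpi_q\ll\omega_*$, the two terms nearly cancel. Indeed, $\omega_kh$ has first differences $O(\ell^C\omega_*^{-1})$ in this region, and the kernels (3.3) have first differences $O(\omega_*^{-2})$.

Taking $p=c_q$, we see that (4.5) is $O(\ell^C\omega_*^{-1})$ in general, and $O(\ell^C\varpi_q\omega_*^{-2})$ if $\sigma=\sigma'$. Since $\alpha_{-q}=(y^+_{-q}+y^-_{-q})/(\sqrt2\varpi_q)$, this proves (4.4).

Next take $p=d_q^{\sigma\sigma'}$. If $\sigma\ne\sigma'$, or if $\varpi_q\gtrsim\omega_*$, then (3.3) gives $|p|\lesssim\varpi_q/(\omega_k\omega_{k+q})$. In the other case we use the cancellation. Thus (4.5) is always $O(\ell^C\varpi_q/(\omega_k\omega_{k+q}))$. Consequently, in both (i) and (ii),
$$
\|{:}Y\rho_q{:}\|_0\le\ell^C\varpi_q/K.
$$
The fourth chaos part of $YH_C$ therefore has squared norm at most
$$
C\sum_q\varpi_q^{-4}\|\rho_q\|_0^2\,\|{:}Y\rho_q{:}\|_0^2\le\ell^C/K^2 .
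$$
This accounts for all terms. ∎

### 4.2. Removal of the cubic terms

**Lemma 4.2.** *Let $G$ be an odd element of the third Wiener chaos whose monomials have the form $y\bar zz$ and total momentum $n$. For every finite $p$,*
$$
\|(\mathcal L-\mathcal L_0)G\|_{L^p(\mu)}\le\ell^C\|G\|_0 .
$$

*Proof.* The function $H_4+H_R+\mathcal V$ depends only on $(A,\phi)$, and the $L^2_x$ norm of its gradient has moments $O(\ell^C)$. Also $\mathbb E_0\|\nabla_{E,\psi}G\|_{L^2_x}^2\lesssim\|G\|_0^2$. Cauchy–Schwarz and Lemma 3.4 give the required bound for this part of the Hamiltonian.

The bracket $\{G,H_3\}$ joins one variable of $G$ to one variable of $H_3$, with a factor equal to their frequency. By (3.4), the kernel of $H_3$ is $O(\varpi_q^{-1}\omega_*^{-1})$. After multiplication by a scalar frequency it is $O(\varpi_q^{-1})$. After multiplication by the photon frequency it is $O(\omega_*^{-1})$. We consider the chaos components of the bracket in turn.

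* In the fourth chaos, the joined momentum is determined by the two remaining variables of $H_3$. By (3.2), this component has squared norm $O(\ell\|G\|_0^2)$.
* The constant and the component of type $yy$ are even. They vanish because the bracket is odd.
* In the component of type $\bar zz$, one scalar variable and the photon variable of $G$ are joined to $H_3$. Fix the remaining variable of $G$. Since $\varpi_q\le2\omega_*$, the kernel is bounded by $C\sum_q|G|\varpi_q^{-1}$. Cauchy–Schwarz in $q$ again gives the squared norm $O(\ell\|G\|_0^2)$.

For the Coulomb term, we have
$$
|\{G,H_C\}|\le g^2\Big(\sum_q\varpi_q^{-2}|\rho_q|^2\Big)^{1/2}\Big(\sum_q\varpi_q^{-2}|\{G,\rho_q\}|^2\Big)^{1/2}.
$$
The first factor has moments $O(\ell^C)$. The bracket $\{G,\rho_q\}$ is even, so its first chaos component, which would be linear in $y$, vanishes. Its third chaos component moves a scalar variable of $G$ from $k$ to $k\pm q$, with a weight bounded by $1+\varpi_q/\omega_{k\pm q}$. Hence
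$$
\sum_q\varpi_q^{-2}\|\{G,\rho_q\}\|_0^2\lesssim\|G\|_0^2\,\sup_k\sum_q(\varpi_q^{-2}+\omega_{k+q}^{-2})\lesssim\ell\|G\|_0^2 .
$$
Minkowski's inequality and Lemma 3.4 complete the proof. ∎

**Proposition 4.3.** *If $h$ is admissible and $W(h)$ is odd, then*
$$
\mathcal LU(h)\simeq-iU(\Omega h)-i(\Omega h,d)\,b-g(h,c)\,\beta .
$$

*Proof.* We have $\mathcal L_0W(h)=-iW(\Omega h)$ and $\mathcal L\alpha=\beta$. By Lemma 4.1(ii), it suffices to prove that $Q\simeq0$.

Each monomial of $Q$ is an eigenfunction of $\mathcal L_0$. Its eigenvalue is $i\Theta$, where
$$
\Theta=\sigma\omega_k-\sigma'\omega_{k+q+n}\mp\varpi_q.
$$
Let $Q_{\rm res}$ be the part of $Q$ with $|\Theta|\le K^{1/2}$. On this set, either $\sigma=\sigma'$ or $\varpi_q\gtrsim\omega_*$. Thus (4.4) bounds its kernel by $\ell^C\omega_*^{-2}$. Replacing $\omega_{k+q+n}$ by $\omega_{k+q}$ changes $\Theta$ by $O(1)$, so Lemma 3.1(i) gives
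$$
\|Q_{\rm res}\|_0^2\le\ell^C\sum_{M\gtrsim K\ \rm dyadic}M^{-1/16}\lesssim\ell^CK^{-1/16}.
$$

Let $G=\mathcal L_0^{-1}(Q-Q_{\rm res})$. By (4.4) and (3.2), we have $\|G\|_0\le\ell^CK^{-1/2}$. Moreover, $G$ is odd, because charge conjugation commutes with $\mathcal L_0$ and with the chaos projections. Finally,
$$
Q=\mathcal LG+Q_{\rm res}-(\mathcal L-\mathcal L_0)G,
$$
and Lemma 4.2 shows that the last term is negligible. ∎

## 5. The current and the initial data

### 5.1. The current

Set $\mathbf J=g\int\overline{X_n}\cdot\mathcal J$, so that $\partial H/\partial\alpha_{-n}=\varpi_n^2\alpha-\mathbf J$. For a vector field $Y$ of zero divergence, integration by parts gives
$$
\mathbb E[(YH)F]=\mathbb E[YF]. \tag{5.1}
$$
Let $Y_0$ be the field (4.1) with $f_1=f_2=\chi c/2$ for all $\sigma,\sigma'$. Then $S_0=Y_0H_0$ is the form $\mathsf J_n$ with the cutoff $\chi$ inserted.

**Proposition 5.1.** *There is $r_N$ with $\|r_N\|\to0$ such that*
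$$
\mathbf J=gY_0H+r_N\simeq gU(\chi c)+r_N .
$$

*Proof.* We first bound $\|\mathbf J\|$. Apply (5.1) with $Y=\partial/\partial\alpha_{-n}$ and $F=\bar\alpha$. By Lemma 3.3(i),
$$
\mathbb E[\mathbf J\bar\alpha]=\varpi_n^2\|\alpha\|^2-1\le0.
$$
Next take $F=\bar{\mathbf J}$. By Lemma 3.3(ii),
$$
\|\mathbf J\|^2=\varpi_n^2\,\mathbb E[\alpha\bar{\mathbf J}]+g^2\sum_j\int|X_{n,j}|^2\,\mathbb E\operatorname{Re}(\bar\phi\,e^{-igaA_j}\tau_j\phi)\le g^2\Sigma. \tag{5.2}
$$

As a function of a real variable $k$,
$$
\cos(ak_1)\,\omega_k^{-2}-2\mathbf u_1(k)^2\omega_k^{-4}=\frac{\partial}{\partial k_1}\big(\mathbf u_1(k)\,\omega_k^{-2}\big).
$$
This function has integral zero over a period cell, and its gradient is $O(\omega_k^{-3})$. Comparing the sum with the integral, and using (3.3) and the lattice symmetries, we obtain the Ward identity
$$
\Sigma=4\sum_k\mathbf u_1(k)^2\omega_k^{-4}+O(m^{-1})=\|\mathsf J_n\|_0^2+O(m^{-1}). \tag{5.3}
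$$

Summing over $\sigma,\sigma'$ shows that $\langle S_0,\rho_n\rangle_0=0$. Lemma 4.1(i) therefore gives
$$
Y_0H\approx S_0-g\langle S_0,\mathsf J_n\rangle_0\,\alpha.
$$
By (4.3),
$$
Y_0\overline{S_0}\approx\|S_0\|_0^2,\qquad Y_0\overline{\mathsf J_n}\approx\langle S_0,\mathsf J_n\rangle_0,
$$
because the Wick ordered parts have kernels $O(\omega_k^{-2})$ supported in $\omega_k\gtrsim K$.

We also have $Y_0(\bar{\mathbf J}-g\overline{\mathsf J_n})\approx0$. Indeed, the $\phi$-gradient of this difference has moments $O(\ell^C)$ in $L^2_x$, while $Y_0\phi$ and $Y_0\bar\phi$ have moments $O(\ell^C/K)$ in $L^2_x$.

Now (5.1) gives
$$
\|Y_0H\|^2\approx\|S_0\|_0^2,\qquad \mathbb E[(Y_0H)\bar{\mathbf J}]\approx g\langle S_0,\mathsf J_n\rangle_0.
$$
Expanding the square and using (5.2) and (5.3), we find
$$
\|\mathbf J-gY_0H\|^2\le g^2\|\mathsf J_n-S_0\|_0^2+O(g^2/m)+o(1).
$$
Under (A), the right-hand side is $O(g^2\log K)+o(1)$. Under (B), we have $S_0=\mathsf J_n$ and $m\to\infty$. In both cases it tends to zero.

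Finally, write $S_0=W(\chi c)+S_1$, where $S_1$ contains the terms with $\sigma\ne\sigma'$. Their frequencies are $\pm(\omega_k+\omega_{k+n})$. Thus $G=\mathcal L_0^{-1}S_1$ has kernel $O(\omega_k^{-2})$ and is negligible. By (4.2), Lemma 4.1(i) applies to $\{G,\cdot\}$ and gives $\mathcal D(S_1)\approx\mathcal LG$. Since $(\chi c,d)=0$, we conclude that
$$
Y_0H\approx\mathcal D(S_0)\simeq\mathcal D(W(\chi c))=U(\chi c).\qquad∎
$$

### 5.2. A central limit theorem

Set $Z_{n,\lambda}=gs\,U(h_\lambda)$. We let $n$ range over a set containing one element of each pair $\{n,-n\}$ of nonzero frequencies.

**Proposition 5.2.** *Under $\mu^{\mathcal V}$, the field $B_N(0)\in H^{-2}$ and any finite collection of the variables $\beta_n,Z_{n,\lambda}$ converge jointly in law. In the limit, the field, the family $(\beta_n)$, and the family $(Z_{n,\lambda})$ are independent.*

*The field has law $\nu$, and the $\beta_n$ are independent standard complex Gaussians. The $Z_{n,\lambda}$ are centered circular complex Gaussians, independent for different $n$, with covariance*
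$$
\frac{\lambda\lambda'}{\lambda+\lambda'}\big(\gamma(\lambda)+\gamma(\lambda')\big). \tag{5.4}
$$
*Moreover, $\|Z_{n,\lambda}\|^2\to\lambda\gamma(\lambda)$.*

*Proof.* We first work under $\mu$. Let $Y_\lambda$ be the field (4.1) with $f_1=f_2=h_\lambda/2$ for $\sigma=\sigma'$, and zero otherwise. Lemmas 3.2 and 3.3(iii) give
$$
\|gs\,(h_\lambda,d)\,b\|\to0. \tag{5.5}
$$
By Lemma 4.1(i) and Proposition 5.1,
$$
Z_{n,\lambda}=gs\,Y_\lambda H+o(1),\qquad \varpi_n^2\alpha_n=\Big(\frac{\partial}{\partial\alpha_{-n}}+gY_0\Big)H+o(1),\qquad \beta_n=\frac{\partial H}{\partial\beta_{-n}}.
$$

Apply any of these vector fields to any of the variables or their conjugates. By (4.3), the result is a constant plus a negligible term. Indeed, the only nonconstant terms are Wick ordered quadratic forms with kernels $O(\ell^C\omega_k^{-2})$ supported in $\omega_k\gtrsim K$.

Formula (5.1) now computes all covariances. It gives
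$$
\mathbb E[Z_{n,\lambda}\overline{Z_{n,\lambda'}}]=g^2ss'(h_\lambda,h_{\lambda'})+o(1),\qquad \varpi_n^2\|\alpha_n\|^2=1+o(1),\qquad\|\beta_n\|^2=1.
$$
The diagonal cases show first that all the variables are bounded in $L^2$. The mixed covariances tend to zero, because $Y_\lambda$ annihilates $\alpha$ and $\beta$. Covariances with nonzero total momentum vanish by translation invariance. Lemma 3.2 gives (5.4).

Let $F$ be a real linear combination of real and imaginary parts of the variables. Then $F=YH+o(1)$ for a field $Y$ of zero divergence such that $YF$ is a constant up to a negligible term. By (5.1), this constant is $\mathbb EF^2+o(1)$. A second application of (5.1) gives
$$
\mathbb E[Fe^{i\theta F}]=i\theta\,\mathbb E[F^2]\,\mathbb E[e^{i\theta F}]+o(1),
$$
locally uniformly in $\theta$. Solving this differential equation for the characteristic function proves joint Gaussianity of the limit.

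Lemma 3.3(i) gives tightness of $B_N(0)$ in $H^{-2}$. Passing from $\mu$ to $\mu^{\mathcal V}$ inserts the bounded continuous weight $e^{-\mathcal V(B)}$. In the limit, this changes $\nu_0$ into $\nu$ and preserves the stated independence. ∎

## 6. Proof of the main results

In this section, norms are taken in $L^2(\mu^{\mathcal V})$. Define
$$
R_\lambda=s(s-\mathcal L)^{-1}=\lambda\int_0^\infty e^{-\lambda t}e^{tT\mathcal L}\,dt .
$$
This is a contraction, and $R_\lambda\mathcal LG=s(R_\lambda G-G)$. Hence $F\simeq0$ implies $\|R_\lambda F\|\to0$.

**Step 1: a resolvent identity.** Let $\mathsf V=\widehat{\mathcal V'(B)}(n)$ and $h=h_\lambda$. The equations of motion and Proposition 5.1 give
$$
\mathcal L\alpha=\beta,\qquad \mathcal L\beta\simeq-\varpi_n^2\alpha-\varpi_n\mathsf V+gU(\chi c)+r_N .
$$
Since $(s+i\Omega)h=\chi c$ and $(\chi c,d)=0$, Proposition 4.3 gives
$$
(s-\mathcal L)U(h)\simeq U(\chi c)-s(h,d)\,b+g(h,c)\,\beta .
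$$
Set $F=\beta+gU(h)+(s+g^2(h,c))\alpha$. The terms containing $U(\chi c)$ and $\beta$ cancel in $(s-\mathcal L)F$, leaving
$$
(s-\mathcal L)F\simeq\big(\varpi_n^2+s^2+g^2s(h,c)\big)\alpha+\varpi_n\mathsf V-r_N-gs(h,d)\,b .
$$
We apply $R_\lambda$ and use Lemma 3.2 and (5.5). The result is
$$
\big(|n|^2+\Gamma(\lambda)\big)R_\lambda\alpha+|n|R_\lambda\mathsf V=\Gamma(\lambda)\,\alpha+s\beta+Z_{n,\lambda}+o(1). \tag{6.1}
$$
In the setting of Theorem 1.1, we have $\Gamma(\lambda)=\lambda/|n|$ and $s\to0$. In that of Theorem 1.2, we have $\Gamma(\lambda)=\lambda^2+\lambda\gamma(\lambda)$ and $s=\lambda$.

**Step 2: tightness.** By (6.1), Proposition 5.2, and the boundedness of $\mathsf V$,
$$
\limsup_{N\to\infty}\|R_\lambda\alpha-\alpha\|\lesssim\frac{1+\lim_N s+\sqrt{\lambda\gamma(\lambda)}}{|n|^2+\Gamma(\lambda)},
$$
with a constant independent of $\lambda$. The right-hand side tends to zero as $\lambda\to\infty$. Also $\|(e^{tT\mathcal L}-1)R_\lambda\alpha\|\le2\lambda t\|\alpha\|$. Consequently,
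$$
\lim_{t\to0}\limsup_{N\to\infty}\ \sup_{0\le t'\le t}\|(e^{t'T\mathcal L}-1)\alpha\|=0. \tag{6.2}
$$

The process $B_N(Tt)$ is stationary. By Lemma 3.3(i), its second moment in $H^{-3/2}$ is bounded uniformly in $N$. On a bounded time interval, we approximate it by keeping finitely many Fourier modes and averaging over short time intervals. By (6.2), the mean-square error in $H^{-2}$ can be made arbitrarily small as $N\to\infty$. This proves tightness in $L^2_{\rm loc}(\mathbb R_+;H^{-2})$.

**Step 3: identification of the limit.** Take a subsequence along which $B_N(T\cdot)$, $B_N(0)$, the $\beta_n$, and the $Z_{n,\lambda}$ with rational $\lambda$ converge jointly in law. Denote the limiting process by $B$. The uniform second moments control the tails of the Laplace integrals, and $\mathcal V'$ is bounded and continuous. Thus (6.1) passes to the limit, where
$$
R_\lambda\alpha=\frac{\lambda}{|n|}\int_0^\infty e^{-\lambda t}\hat B(t,n)\,dt,
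$$
and similarly for $\mathsf V$.

In the settings of Theorems 1.1 and 1.2, respectively, (5.4) is the covariance of
$$
\sqrt{\frac2{|n|}}\ \lambda\int_0^\infty e^{-\lambda t}\hat\xi(t,n)\,dt,\qquad\qquad \kappa\lambda\int_0^\infty e^{-\lambda t}\hat\zeta(t,n)\,dt .
$$
These Laplace transforms determine the noise, unless $\kappa=0$, when it is absent. By Proposition 5.2, we may therefore realize the limits of the $Z_{n,\lambda}$ in this form, with the noise independent of the initial data.

After multiplication by $|n|^2$, the limit of (6.1) in the first setting is the Laplace transform of the $n$-th mode of (1.4). After multiplication by $|n|$, the limit in the second setting is the Laplace transform of the $n$-th mode of (1.5), with $\partial_t\hat B(0,n)=|n|\beta_n$.

Regard $\mathcal V'(B)$ as a given bounded force. Uniqueness of the Laplace transform shows that $B$ agrees, for almost every time, with the solution of the resulting linear equation. Hence $B$ solves (1.4) or (1.5), respectively. Since the nonlinearity is Lipschitz, Gronwall's inequality identifies it with the unique solution. Every subsequential limit thus has the same law.

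Finally, (6.2) and stationarity show that the value of $B_N(T\cdot)$ at any fixed time is approximated in mean square by a short time average. The limiting solution is continuous, so all finite-dimensional distributions converge. This proves Theorems 1.1 and 1.2. ∎
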